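\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{introfinite}{Theorem \ref{finite}}
\newtheorem*{introgap}{Theorem \ref{gap}}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\HH}{{\mathfrak H}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dia}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
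\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Correspondences and symmetric powers of modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a prime $p$, we prove that the $d$-th symmetric power of $X_1(p)$
maps finitely to the winding quotient of the Jacobian whenever
$d\ll_\eps p^{1-\eps}$. The exponent is optimal, and in this range the
points of degree $d$ can be effectively determined. The proof rests on
a classification of the self-correspondences of $X_1(p)$ of degree at
most a small constant times $p^2$: they are all of Hecke type.
\end{abstract}
\maketitle

\section{Introduction}\label{introduction}

An elliptic curve over a number field of degree $d$, together with a
rational point of prime order $p$, gives a rational point on the
symmetric power $X_1(p)^{(d)}$ of the modular curve $X_1(p)$. The
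basic tool for studying such points is the winding quotient $J_e$ of
the Jacobian of $X_1(p)$. Its holomorphic differentials are spanned by
the weight two newforms $f$ with $L(f,1)\neq0$, and the group
$J_e(\QQ)$ is finite by a theorem of Kato (\cite{kato}, Corollary
14.3; see also \cite{dkss}). After the choice of a rational cusp
$x_0$ one has a morphism
$$
\phi_d\colon X_1(p)^{(d)}\longrightarrow J_e,\qquad
D\longmapsto [D-d\,x_0],
$$
and the points of degree $d$ lie in finitely many of its fibers. One
would therefore like to know for which $d$ the fibers are finite. The
difficulty is that little is known about the forms with $L(f,1)=0$,
which make up the kernel of the projection to $J_e$.

Maps of this kind have mostly been studied near a cusp, and on
$X_0(p)$. The formal immersion criteria of Mazur \cite{mazur} and
Kamienny \cite{kamienny} led to Merel's uniform boundedness theorem
\cite{merel} and to Oesterl\'e's bound $p\le(3^{d/2}+1)^2$ (see
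\cite{dkss}), which disposes of the degrees up to a constant times
$\log p$. In characteristic zero, VanderKam \cite{vanderkam} verified
the criterion at the cusp for $d\ll p^{1/2-\eps}$. This shows that the
map is generically finite, but it does not control the other fibers.
By Faltings' theorem on subvarieties of abelian varieties and the
results of Frey \cite{frey} and Abramovich \cite{abramovich}, the
curve $X_1(p)$ has finitely many points of degree $d$ as long as $d$
is at most a small constant times $p^2$. That argument gives no way of
finding them. Parent \cite{parent} proposed to obtain effective
results from the global geometry of the maps to winding quotients, and
carried this out for quadratic points on $X_0(p)$ under a conjecture
of Brumer on the dimension of the quotient. More recently, Derickx and
Stoll \cite{derickx.stoll} deduced the bound $p\le 3d+1$ for large $d$
from conjectures on the sparsity of newforms of unexpectedly high
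analytic rank.

Here we determine, unconditionally and up to a factor $p^\eps$, the
range of $d$ in which all fibers of $\phi_d$ are finite.

\begin{introfinite}
For every $\eps>0$ there is an effective constant $c(\eps)>0$ such
that $\phi_d$ is a finite morphism for all primes $p\geq5$ and all
$d\le c(\eps)p^{1-\eps}$. It is not finite for $d\geq p-1$.
\end{introfinite}

It follows that in this range there is an algorithm that finds all
points of degree $d$ on $X_1(p)$, over all number fields at once
(Corollary \ref{effective}). One expects that for large $p$ these
points are cusps. We do not prove this (see Remark \ref{final}).

A curve in a fiber of $\phi_d$ gives rise to a divisor on the square
of $X_1(p)$, so the problem leads one to ask which curves this surface
contains. Besides the fibers of the two projections there are the
Hecke curves, which are the images of the graphs of rational M\"obius
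transformations. We show that there is nothing else until the degree
becomes comparable with the genus. Let $\mu$ be the degree of $X_1(N)$
over the $j$-line, so that $\mu=(p^2-1)/2$ for $N=p$.

\begin{introgap}
Let $N\geq 5$, and let $C$ be an effective divisor on
$X_1(N)\times X_1(N)$ that contains no fiber and has degree $d_1(C)$
over the first factor. Assume that either
\begin{enumerate}
\item $N$ is prime and $d_1(C)\le\mu/2070$, or
\item $C$ is defined over $\QQ$ and $d_1(C)\le\mu/(230(\ell+1))$ for
some prime $\ell\nmid N$.
\end{enumerate}
Then $C$ is a sum of Hecke curves.
\end{introgap}

Up to the constant, the bound in (1) is best possible. The closest
earlier results concern automorphisms, that is, correspondences of
degree one. The device of commuting an automorphism with a Hecke
operator and then appealing to the gonality comes from that setting;
see Kenku and Momose \cite{kenku.momose} and Dose, Lido and Mercuri
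\cite{dlm}. The principle that a correspondence commuting with a Hecke
correspondence is itself of Hecke type is due to Clozel and Ullmo
\cite{clozel.ullmo}. Lazarsfeld and Martin \cite{lazarsfeld.martin}
studied self-correspondences of least degree on very general curves,
and Bakker and Tsimerman \cite{bakker.tsimerman} treated curves of
bounded gonality on diagonal quotients of $X(p)\times X(p)$.

Section \ref{correspondences} contains the proof of Theorem \ref{gap}.
In Section \ref{intersections} we bound the intersection number of a
curve with a sum of Hecke correspondences (Theorem \ref{bound}). The
Hodge index theorem does this for curves of large degree. By Theorem
\ref{gap} the remaining ones are Hecke curves, for which we count the
intersection points. In Section \ref{winding} we construct a divisor
that acts on most newforms approximately by $L(f,1)$, intersect it
with the divisor attached to a curve in a fiber of $\phi_d$, and
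obtain Theorem \ref{finite}.

\section{Correspondences of small degree}\label{correspondences}

Let $N\geq5$ and $\Gamma=\Gamma_1(N)$. This group acts freely on the
upper half plane $\HH$, and $Y=\Gamma\backslash\HH$ classifies
elliptic curves $E$ with a point $P$ of order $N$, the point $\tau$
corresponding to $(\CC/(\ZZ\tau+\ZZ),1/N)$. Let $X=X_1(N)$ be the
compactification of $Y$, with the model over $\QQ$ given by this
moduli problem. Let $g$ be its genus and $J$ its Jacobian. We have
$2g-2<\mu/6$. Unless a field is mentioned, we work over $\CC$.

For a divisor $C$ on $X\times X$, possibly with real coefficients, we
write $d_1(C)$ and $d_2(C)$ for its degrees over the two factors, and
we put
$$
\deg C=d_1(C)+d_2(C).
$$
By a \emph{correspondence} we mean an effective integral divisor that
contains no fiber of either projection. It sends a point $x$ to a
divisor $C(x)$ of degree $d_1(C)$. It induces an endomorphism $C_*$ of
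$J$ and, by pullback, an endomorphism $C^*$ of the space
$S_2(\Gamma)=H^0(X,\Omega^1)$. We denote the transpose by $C^t$, the
diagonal by $\Delta$, and composition by juxtaposition.

\begin{definition}
A \emph{Hecke curve} is the closure $H_\alpha\subset X\times X$ of the
image of the map $\tau\mapsto(\tau,\alpha\tau)$, where
$\alpha\in\GL_2^+(\QQ)$.
\end{definition}

For $a$ and $n$ prime to $N$ we have the correspondences
$$
\dia a(E,P)=(E,aP),\qquad T_n(E,P)=\sum_{|G|=n}(E/G,P),
$$
where $G$ runs over the subgroups of $E$ of order $n$. They are sums
of Hecke curves, they commute with one another, and they induce the
usual operators on $S_2(\Gamma)$ (see \cite{diamond.shurman}, Chapter
5). Both degrees of $T_n$ equal the divisor sum $\sigma(n)$, and
$T_n^t=\dia n^{-1}T_n$. We will use the following bound.

\begin{theorem}\label{gonality}
\emph{(\cite{abramovich})}
A nonconstant rational function on $X$ has degree at least $7\mu/800$.
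\end{theorem}

\begin{lemma}\label{equal}
Let $A$ and $B$ be correspondences with $A_*=B_*$ and
$d_1(A)=d_1(B)\le\mu/230$. Then $A=B$.
\end{lemma}

\begin{proof}
For any $x,x'\in X$, the effective divisors $A(x)+B(x')$ and
$A(x')+B(x)$ are linearly equivalent. Their degree is at most
$\mu/115<7\mu/800$, so they are equal. Hence $A(x)-B(x)$ does not
depend on $x$, and $A-B$ is a combination of fibers. Since neither $A$
nor $B$ contains a fiber, $A=B$.
\end{proof}

The next statement is of the type proved in \cite{clozel.ullmo}. In
our situation it has a short direct proof.

\begin{proposition}\label{commute}
Let $\ell\nmid N$ be a prime, and let $T$ be either $T_\ell$ or
$T_\ell^tT_\ell$. A correspondence $C$ with $CT=TC$ is a sum of Hecke
curves.
\end{proposition}

\begin{proof}
Both $T$ and $T^t$ preserve $Y$ and the set of cusps. The orbit of
$\tau\in Y$ under either of them contains points with the invariants
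$j(\ell^{2k}\tau)$ for all $k\geq0$, so it is infinite. Therefore a
finite subset of $X$ that is stable under $T$ or under $T^t$ consists
of cusps.

The union of the supports of the divisors $C(x)$, where $x$ runs over
the cusps, is finite and stable under $T$. So $C$ takes cusps to
cusps. The same holds for $C^t$, which commutes with $T^t$. Thus
$C\cap(Y\times Y)$ is finite over each factor $Y$.

Call $x\in Y$ ramified for a correspondence if one of its local
analytic branches above $x$ has degree greater than one over the first
factor. Near any point of $Y$, the correspondence $T$ is a sum of
graphs of local isomorphisms. Consequently $x$ is ramified for $TC$ if
and only if it is ramified for $C$, whereas it is ramified for $CT$ if
and only if some point of $T(x)$ is ramified for $C$. The finite set
of points of $Y$ ramified for $C$ is therefore stable under $T^t$, and
so it is empty. The same reasoning applies to $C^t$.

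It follows that the normalization of any component of
$C\cap(Y\times Y)$ is a finite unramified cover of $Y$ under both
projections. Identify its universal cover with $\HH$ by means of the
first projection. The second projection then lifts to an element of
$\PGL_2^+(\RR)$ that commensurates $\Gamma$, and such an element lies
in $\PGL_2^+(\QQ)$.
\end{proof}

\begin{theorem}\label{gap}
Let $C$ be a correspondence on $X_1(N)$, where $N\geq5$. Assume that
either
\begin{enumerate}
\item $N$ is prime and $d_1(C)\le\mu/2070$, or
\item $C$ is defined over $\QQ$ and $d_1(C)\le\mu/(230(\ell+1))$ for
some prime $\ell\nmid N$.
\end{enumerate}
Then $C$ is a sum of Hecke curves.
\end{theorem}

\begin{proof}
In case (1) put $\ell=2$ and $T=T_2^tT_2=\dia2^{-1}T_2^2$, so that
$d_1(T)=9$. In case (2) put $T=T_\ell$. In both cases
$d_1(CT)=d_1(TC)\le\mu/230$. By Lemma \ref{equal} and Proposition
\ref{commute}, it suffices to show that $C_*$ commutes with $T_*$.

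Take the Tate module of $J$ at a prime other than $\ell$, and extend
scalars to an algebraically closed field. The result is a direct sum
of irreducible two-dimensional Galois representations attached to
newforms. On each summand $T_\ell$ and $\ell\dia\ell$ act as scalars,
namely the trace and the determinant of a Frobenius element at $\ell$
(see \cite{diamond.shurman}, Chapters 8 and 9, and \cite{ribet},
Theorem 2.3). In case (2) the map $C_*$ is Galois equivariant, so it
has nonzero components only between isomorphic summands. Hence it
commutes with $T_*$.

In case (1) none of the newforms has complex multiplication. Indeed,
such a form of prime level would come from a Hecke character $\psi$ of
conductor one of an imaginary quadratic field, with $\psi((z))=z$ for
all $z\neq0$, and this is absurd for $z=-1$. The summands therefore
remain irreducible on every open subgroup of the Galois group
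(\cite{ribet}, Section 4). The endomorphism $C_*$ is defined over a
number field, so it commutes with an open normal subgroup. If it has a
nonzero component between two summands, then by Schur's lemma one is a
twist of the other by a character. Now $T_*$ acts on a summand by
twice the square of the trace of Frobenius divided by its determinant,
and twisting does not change this number. So again $C_*$ commutes with
$T_*$.
\end{proof}

\begin{remark}
The curve $j(x)j(y)=1$ is defined over $\QQ$ and has $d_1=\mu$, and
none of its components is a Hecke curve. So the dependence on $\mu$
cannot be improved. By pulling back to $X_1(p)$ one obtains the
conclusion of the theorem for all correspondences on $X_0(p)$ with
$d_1\le(p+1)/2070$.
\end{remark}

\section{Intersections with Hecke correspondences}
\label{intersections}

From now on $N=p$ is prime, so that $g=(p-5)(p-7)/24$. In this section
$p\geq17$. All implied constants are effective and depend at most on
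$\eps$.

For real divisors $A$ and $B$ on $X\times X$, the Lefschetz formula
gives
\begin{equation}\label{lefschetz}
(A,B):=d_1(A)d_2(B)+d_2(A)d_1(B)-A\cdot B
=2\operatorname{Re}\Tr\bigl((A^t)^*B^*\bigr),
\end{equation}
the trace being taken on $S_2(\Gamma)$ (see \cite{fulton}, Section
16.1). Since $(A^t)^*$ is the Petersson adjoint of $A^*$, this
symmetric form is positive semidefinite; this is the Hodge index
theorem for $X\times X$. We write $\|A\|^2=(A,A)$. The surface
$X\times X$ contains no rational curves, so by adjunction
\begin{equation}\label{adjunction}
A\cdot A\geq-(2g-2)\deg A
\end{equation}
for every irreducible curve $A$, and hence for every reduced one. For
such $A$ we get
\begin{equation}\label{norm}
\|A\|^2\le\tfrac12(\deg A)^2+\tfrac16\,\mu\deg A.
\end{equation}

Let $T_n^\circ$ be the part of $T_n$ given by the cyclic subgroups, so
that
\begin{equation}\label{cyclic}
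T_n=\sum_{k^2\mid n}\dia k\,T^\circ_{n/k^2}.
\end{equation}
Between two isogenous curves without complex multiplication there is
exactly one cyclic isogeny up to sign. Hence the correspondences
$\dia bT_n^\circ$, for $b\in\FF_p^*/\{\pm1\}$ and $p\nmid n$, are
reduced, and no two of them have a common component.

\begin{definition}
For $1\le M\le p^{3/2}$ we put
$$
S_M=\sum_{n\le M,\ p\nmid n}T_n.
$$
If $C$ is an irreducible curve, then $S_M^C$ denotes the sum of the
components of $S_M$ other than $C$.
\end{definition}

The integers $k$ that occur in \eqref{cyclic} for $n\le M$ are less
than $p/2$, so $S_M$ is reduced. Its degree is at most $2M^2$. Our aim
is to bound $C\cdot S_M^C$. We begin by sorting the Hecke curves into
two kinds.

\begin{definition}
A Hecke curve $H$ is \emph{reversing} if $\dia aH=H\dia a^{-1}$ for
all $a\in\FF_p^*$. For $a\in\FF_p^*$ and any integer $m\geq1$ we put
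$H_{m,a}=\dia a^{-1}H_{\diag(1,m)}$.
\end{definition}

The curve $H_{m,a}$ carries a family of cyclic isogenies
$\varphi\colon E\to E'$ of degree $m$ with $\varphi(P)=aP'$. For
general $\tau$ the points $(\tau+k)/m$ with $0\le k<m$ are distinct in
$Y$, so $\deg H_{m,a}\geq m$.

\begin{lemma}\label{kinds}
If a Hecke curve $H$ is not reversing, then $H$ or $H^t$ is one of the
curves $H_{m,a}$.
\end{lemma}

\begin{proof}
Write $H=H_\alpha$, with $\alpha$ a primitive integral matrix of
determinant $m$. The closure of $\Gamma$ in $\SL_2(\widehat\ZZ)$ is
$\bar\Gamma=I\times\prod_{\ell\neq p}\SL_2(\ZZ_\ell)$, where
$I\subset\SL_2(\ZZ_p)$ consists of the matrices that are upper
unipotent modulo $p$. By density
$\bar\Gamma\alpha\bar\Gamma=\bar\Gamma\alpha\Gamma$, so the rational
elements of this set form $\Gamma\alpha\Gamma$. Thus $H$ is determined
by the local double cosets of $\alpha$. Those at the primes
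$\ell\neq p$ depend only on $m$. At $p$, the Iwahori--Bruhat
decomposition gives $\alpha\in I\nu I$ for a primitive monomial matrix
$\nu$ over $\ZZ_p$ of determinant $m$.

The operator $\dia a$ is induced by an element of $\Gamma_0(p)$ that
lies in $\diag(a^{-1},a)I$, and this coset normalizes $I$. If $\nu$ is
antidiagonal, then $\diag(a^{-1},a)\nu=\nu\diag(a,a^{-1})$, so $H$ is
reversing. If $\nu$ is diagonal, then one of its entries is a unit.
Replacing $\alpha$ by $m\alpha^{-1}$ if necessary, which transposes
$H$, we may assume that $\nu=\diag(a,a^{-1})\diag(1,m)$ with
$a\in\ZZ_p^*$. Then $H=H_{m,a}$.
\end{proof}

\begin{proposition}\label{interior}
Suppose that $H$ or $H^t$ equals $H_{m,a}$, with $m\le p^2$. The
points of $Y\times Y$ contribute $O(p^\eps(pM+M^2)m)$ to
$H\cdot S_M^H$.
\end{proposition}

\begin{proof}
On $Y\times Y$ the local branches of Hecke curves are graphs of
M\"obius transformations. Two distinct branches through a point meet
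transversally, because an automorphism of $\HH$ is determined by its
value and its derivative at one point. So we have to count pairs of
branches, one of $H$ and one of $S_M^H$, through a common point
$((E,P),(E',P'))$.

Each branch is determined by the isogeny that it carries. The branch
of $S_M^H$ gives an isogeny $\beta\colon E\to E'$ with $\beta(P)=P'$,
of degree $n\le M$ prime to $p$. If $H=H_{m,a}$, the branch of $H$
gives $\varphi\colon E\to E'$ of degree $m$ with $\varphi(P)=aP'$, and
we put $\gamma=\hat\beta\varphi$, where $\hat\beta$ is the dual
isogeny. Otherwise it gives $\varphi\colon E'\to E$ of degree $m$ with
$\varphi(P')=aP$, and we put $\gamma=\varphi\beta$. In both cases
$\gamma$ is an endomorphism of $E$ of degree $mn$. It is not an
integer, since the branches are distinct. Its trace $t$ therefore
satisfies $t^2<4mn$.

The point $P$ is an eigenvector of $\gamma$ on $E[p]$, with eigenvalue
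$an$ in the first case and $a$ in the second. Accordingly
$$
t\equiv an+a^{-1}m\quad\text{or}\quad t\equiv a+a^{-1}mn\pmod p.
$$
We claim that $O(\sqrt{mM}\,(1+M/p))$ pairs $(t,n)$ can occur. If
$p\nmid m$, this holds because $t$ determines $n$ modulo $p$. If
$p\mid m$, we use that $n$ determines $t$ modulo $p$. This leaves at
most $M(1+4\sqrt{mM}/p)$ pairs, and
$M\le\sqrt{mM}\sqrt{M/p}\le\sqrt{mM}\,(1+M/p)$.

Now fix $(t,n)$, and put $\delta=4mn-t^2$. The pair of branches is
determined by $(E,\gamma)$, the point $P$, and the kernel of the
isogeny $E\to E'$ through which $\gamma$ was factored. This kernel is
a subgroup of $\ker\gamma$ of prescribed order. Let $k$ be the index
of $\ZZ[\gamma]$ in $\End E$. Then $k^2\mid\delta$, and for a given
$k$ the number of pairs $(E,\gamma)$ is at most twice the class number
of discriminant $-\delta/k^2$, which is $O(\delta^{1/2+\eps}/k)$.

Let $c$ be the largest integer dividing $\gamma$ in $\End E$. Then
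$c\mid k$, and $p\nmid c$ because $\gamma(P)\neq0$. The group
$\ker\gamma$ is the product of $\ZZ/c\ZZ$ and a cyclic group. A
subgroup of given order is determined by its image in $\ZZ/c\ZZ$ and a
homomorphism from that image to a certain cyclic group, so there are
at most $\sigma(c)$ of them. If $\gamma$ is not a scalar on $E[p]$,
there are fewer than $p$ choices for $P$. If it is a scalar, there are
fewer than $p^2$ choices, but then $p\mid k$, so that $c\mid k/p$ and
$\sigma(c)\le\sigma(k)/p$. In either case there are at most
$p\,\sigma(k)$ choices for the subgroup and $P$ together.

The contribution of $(t,n)$ is thus
$$
\ll p\,\delta^{1/2+\eps}\sum_{k^2\mid\delta}\frac{\sigma(k)}k
\ll p\,\delta^{1/2+2\eps}.
$$
Since $\delta\le4mM\le4p^4$, the proposition follows on multiplying by
the number of pairs $(t,n)$ and renaming $\eps$.
\end{proof}

\begin{proposition}\label{cusps}
For every Hecke curve $H$, the points outside $Y\times Y$ contribute
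at most $(pM+M^2)\deg H$ to $H\cdot S_M^H$.
\end{proposition}

\begin{proof}
Both coordinates of such an intersection point are cusps. The cusps
form two orbits of size $(p-1)/2$ under the diamond operators, those
of $\infty$ and of $0$. Consider first the points with first
coordinate $\infty$. We use the local parameter $q=\ee^{2\pi\ii\tau}$
there, and its translate $q'$ at each cusp $\dia b\infty$ of the
second factor. We have
$$
T_n(\tau)=\sum_{uv=n}\ \sum_{0\le k<v}
\dia u\Bigl(\frac{u\tau+k}v\Bigr).
$$
So each factorization $n=uv$ gives $v$ Puiseux series
$q'=\zeta q^{u/v}$ at the cusp $\dia u\infty$, with $\zeta$ a root of
unity. Likewise, $H$ is described at the cusps $\dia b\infty$ by at
most $d_1(H)$ series $q'=\zeta q^s$ in all, with $s$ positive and
rational.

The intersection number is the sum of the orders in $q$ of the
differences, taken over all pairs consisting of a series of $H$ and a
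series of $S_M^H$ at the same cusp. The two monomials in a pair are
distinct, so the order of their difference is at most $u/v$. A series
of $H$ at $\dia b\infty$ therefore contributes at most
$$
\sum_{\substack{u\le M\\ u\equiv\pm b\bmod p}}\ \sum_{v\le M/u}
v\cdot\frac uv\le 2M\Bigl(1+\frac Mp\Bigr).
$$
The automorphisms $\dia a\times\dia a$ preserve $S_M$ and permute the
Hecke curves. Hence the same bound holds above every cusp in the orbit
of $\infty$, and these cusps contribute at most $(pM+M^2)d_1(H)$
together.

The Fricke involution $w$ exchanges the two orbits and satisfies
$wT_nw=T_n^t$. So the map $(x,y)\mapsto(wy,wx)$ preserves $S_M$,
permutes the Hecke curves, and exchanges $d_1$ and $d_2$. As $T_n$
preserves each orbit of cusps, it follows that the remaining points
contribute at most $(pM+M^2)d_2(H)$.
\end{proof}

\begin{theorem}\label{bound}
Let $C$ be an irreducible correspondence that is not a reversing Hecke
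curve. For $1\le M\le p^{3/2}$,
$$
C\cdot S_M^C\ll p^\eps(pM+M^2)\deg C.
$$
\end{theorem}

\begin{proof}
Suppose that $\deg C>\mu/2070$. Then \eqref{norm} gives
$\|C\|\le19\deg C$. It also gives $\|S_M^C\|\ll pM+M^2$. By
\eqref{lefschetz} and the Cauchy--Schwarz inequality,
$$
C\cdot S_M^C\le\deg C\,\deg S_M^C+\|C\|\,\|S_M^C\|
\ll(pM+M^2)\deg C.
$$
If $\deg C\le\mu/2070$, then $C$ is a Hecke curve by Theorem
\ref{gap}. By Lemma \ref{kinds}, either $C$ or $C^t$ is some
$H_{m,a}$, and $m\le\deg C\le p^2$. Now apply Propositions
\ref{interior} and \ref{cusps}.
\end{proof}

\section{The winding quotient}\label{winding}

Since the level is prime, the normalized newforms $f=\sum a_nq^n$ form
an orthogonal basis of $S_2(\Gamma)$. Let $W$ be the span of those
with $L(f,1)\neq0$; it is the pullback of $H^0(J_e,\Omega^1)$. We need
a divisor that almost annihilates the other newforms and contains the
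diagonal with coefficient close to one. As in analytic work on the
winding element (cf.\ \cite{vanderkam}), we obtain it by smoothly
truncating the series for $L(f,1)$. We assume that $p>100$ until the
statement of Theorem \ref{finite}.

\begin{definition}
We define real divisors on $X\times X$ by
$$
\Lambda=\sum_{n\le p\log p,\ p\nmid n}\frac{\ee^{-2\pi n/p}}n\,T_n,
\qquad
\Lambda_0=\frac2{p-1}\sum_{a\in\FF_p^*/\{\pm1\}}\dia{a^2}\Lambda,
\qquad Z=\Lambda-\Lambda_0.
$$
The eigenvalue of $Z^*$ on a newform $f$ is denoted by $z_f$.
\end{definition}

We have $d_1(Z)=d_2(Z)=0$, so that $A\cdot Z=-(A,Z)$ for every divisor
$A$. If $f$ has character $\chi$, then $z_f=0$ when $\chi^2=1$, and
otherwise $z_f$ is the eigenvalue of $\Lambda^*$ on $f$.

\begin{lemma}\label{small}
If $L(f,1)=0$, then $|z_f|\le1/100$.
\end{lemma}

\begin{proof}
Since $L(f,1)=2\pi\int_0^\infty f(\ii y)\,dy$ vanishes,
$$
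\sum_{n\geq1}\frac{a_n}n\,\ee^{-2\pi n/p}
=2\pi\int_{1/p}^\infty f(\ii y)\,dy
=-2\pi\int_0^{1/p}f(\ii y)\,dy.
$$
The functional equation gives $|f(\ii/py)|=py^2|f(\ii y)|$, and the
Ramanujan bound gives $|a_n|\le2n$. So the right hand side has
absolute value at most
$$
2\pi\int_1^\infty|f(\ii y)|\,dy\le2\sum_{n\geq1}\ee^{-2\pi n}<0.004.
$$
In the series on the left, the terms with $p\mid n$ also contribute
less than $0.004$ in absolute value, and those with $n>p\log p$
contribute less than $p^{-5}$. The remaining terms add up to the
eigenvalue of $\Lambda^*$.
\end{proof}

\begin{proposition}\label{upper}
Let $R$ be a correspondence that contains $\Delta$ with multiplicity
exactly $r$. Then
$$
R\cdot Z\le-r(g-1)+O(p^{1+\eps}\deg R).
$$
\end{proposition}

\begin{proof}
By additivity we may assume that $R=C$ is irreducible. If $C$ is a
reversing Hecke curve, then $C\neq\Delta$, and $C^*$ sends forms of
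character $\chi$ to forms of character $\chi^{-1}$. In the basis of
newforms, its diagonal entries vanish unless $\chi^2=1$, and in that
case $z_f=0$. Hence $C\cdot Z=0$ by \eqref{lefschetz}.

For any other $C$, let $\kappa$ and $\kappa_0$ be its coefficients in
$\Lambda$ and $\Lambda_0$. Since $\Lambda_0-\kappa_0C$ is effective
and does not contain $C$,
\begin{equation}\label{three}
C\cdot Z\le C\cdot(\Lambda-\kappa C)-\kappa_0\,C\cdot C
+\kappa\,C\cdot C.
\end{equation}
We estimate the three terms in turn.

Let $M$ run over the numbers $1,2,4,\ldots$ below $2p\log p$, all of
which are less than $p^{3/2}$. The divisor
$\sum_M\frac2MS_M-\Lambda$ is effective. So Theorem \ref{bound},
applied with $\eps/2$, gives
$$
C\cdot(\Lambda-\kappa C)\le\sum_M\frac2M\,C\cdot S_M^C
\ll p^{\eps/2}\sum_M(p+M)\deg C\ll p^{1+\eps}\deg C.
$$

The curve $C$ is a component of at most one of the correspondences
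$\dia bT_n^\circ$. For each $k$, the equation $a^2k=b$ has at most two
solutions $a$ in the cyclic group $\FF_p^*/\{\pm1\}$. By
\eqref{cyclic} it follows that
$\kappa_0\le\frac4{p-1}\sum_{k\geq1}k^{-2}$. Hence the second term of
\eqref{three} is at most $O(p\deg C)$, by \eqref{adjunction}.

Finally, if $\kappa\neq0$, then $C$ is a component of exactly one of
the $T_n$ in $\Lambda$, and $\kappa=\ee^{-2\pi n/p}/n$. Since
$C\cdot C\le2d_1(C)d_2(C)\le2\sigma(n)\deg C$, the third term is at
most $O(p^\eps\deg C)$. For $C=\Delta$ it equals
$-\ee^{-2\pi/p}(2g-2)$, which is at most $-(g-1)$.
\end{proof}

We can now prove the theorem announced in the introduction.

\begin{theorem}\label{finite}
For every $\eps>0$ there is an effective constant $c(\eps)>0$ such
that $\phi_d\colon X_1(p)^{(d)}\to J_e$ is a finite morphism for all
primes $p\geq5$ and all $d\le c(\eps)p^{1-\eps}$. It is not finite for
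$d\geq p-1$.
\end{theorem}

\begin{proof}
For the first assertion we may assume that $p>100$, by taking
$c(\eps)<1/100$. Suppose that $\phi_d$ is not finite. Since it is
proper, there are a smooth connected projective curve $B$ and a
nonconstant map $B\to X^{(d)}$ whose composition with $\phi_d$ is
constant. Pull back the universal divisor to $B\times X$, and discard
the components of the form $B\times\{x\}$. We obtain an effective
divisor $\mathcal D$ without fibers, of degree at most $d$ over $B$
and of some degree $s\geq1$ over $X$. The induced map
$\mathcal D^*\colon S_2(\Gamma)\to H^0(B,\Omega^1)$ vanishes on $W$.

Consider the correspondence $R=\mathcal D\,\mathcal D^t$ on $X$, and
let $r$ be the multiplicity of $\Delta$ in $R$. For $x\in X$, each of
the $s$ points $b$ of $\mathcal D^t(x)$, counted with multiplicity,
satisfies $x\in\mathcal D(b)$. Hence $r\geq s\geq1$, and
\begin{equation}\label{degree}
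\deg R\le2ds\le2dr.
\end{equation}

The operator $R^*$ is the product of $\mathcal D^*$ and its adjoint.
It is therefore Hermitian and positive semidefinite, and it vanishes
on $W$. So its diagonal entries $\rho_f$ in the basis of newforms are
nonnegative, and they are zero unless $L(f,1)=0$. By \eqref{lefschetz}
and Lemma \ref{small},
$$
R\cdot Z=-2\operatorname{Re}\sum_f\rho_fz_f
\geq-\frac2{100}\sum_f\rho_f=-\frac1{100}(R,\Delta).
$$
Since $R-r\Delta$ is effective and does not contain $\Delta$,
$$
(R,\Delta)=\deg R-R\cdot\Delta\le\deg R+r(2g-2).
$$
Comparing these inequalities with Proposition \ref{upper} and using
\eqref{degree}, we find that
$$
r(g-1)\ll p^{1+\eps}\deg R\ll p^{1+\eps}dr.
$$
As $g-1\gg p^2$, this gives $d\gg p^{1-\eps}$.

For the second assertion, consider the map
$\pi\colon X\to X_0(p)/w$, of degree $p-1$. Its fibers form a curve in
$X^{(p-1)}$, on which a differential $\omega$ of $X$ induces the trace
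$\pi_*\omega$. The pullbacks of the differentials on $X_0(p)/w$ are
spanned by newforms with sign $-1$ in the functional equation, so they
are orthogonal to $W$. Thus $\pi_*W=0$, and $\phi_{p-1}$ contracts
this curve. For larger $d$ one adds a fixed divisor.
\end{proof}

\begin{corollary}\label{effective}
There is an algorithm which, given a prime $p\geq5$ and an integer
$d\le c(\eps)p^{1-\eps}$, lists all points of degree at most $d$ over
$\QQ$ on $X_1(p)$.
\end{corollary}

\begin{proof}
With modular symbols one computes an integral combination $U$ of Hecke
and diamond operators such that the image of $U^*$ is $W$. Then $U_*$
is the composition of $J\to J_e$ with a homomorphism that has finite
kernel. By Kato's theorem $U_*J(\QQ)$ is a torsion subgroup of
$J(\QQ)$, so it is killed by the computable integer $n=|J(\FF_3)|$.
Thus every $D\in X^{(d)}(\QQ)$ satisfies the linear equivalence
$$
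n\,U(D-d\,x_0)\sim0.
$$
This is an explicit algebraic condition on $D$. By Theorem
\ref{finite} it has finitely many solutions in
$X^{(d)}(\overline\QQ)$, and these can be found by elimination. Every
point of degree at most $d$ lies in the support of a rational
solution, namely its Galois orbit plus a multiple of $x_0$.
\end{proof}

\begin{remark}\label{final}
1) The proof of Theorem \ref{finite} assumes no lower bound for
$\dim J_e$. Theorem \ref{gap} is what makes this possible. For a curve
of bounded degree, the Hodge index argument in Theorem \ref{bound}
would lose a factor of about $p$, and the final inequality would say
nothing about $d$.
\hfill\par 2) We have not shown that the points in Corollary
\ref{effective} are cusps. That would give $p\ll d^{1+\eps}$ for the
torsion primes in degree $d$, close to the conditional bound of
\cite{derickx.stoll}. Our argument shows that the fibers of $\phi_d$
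are finite, but not that they are single points.
\hfill\par 3) The least $d$ for which $\phi_d$ is not finite lies
between $c(\eps)p^{1-\eps}$ and $p-1$. We do not know whether it
equals $p-1$ for all large $p$.
\end{remark}

\end{document}
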